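\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\M}{{\mathcal M}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\R}{\mathbb R}
\renewcommand{\t}{\mathfrak{t}}
\newcommand{\D}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\tR}{\widetilde{R}}
\newcommand{\av}[1]{\langle #1 \rangle}
\newcommand{\const}{\operatorname{const.}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\dvol}{\operatorname{dvol}}
\newcommand{\ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
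\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\begin{abstract}
We show that a three-dimensional Ricci flow through singularities is the
canonical one as soon as its scalar curvature is bounded below and its
spacetime is complete at the curvature scale. Pinching, noncollapsing and
canonical neighborhoods need not be assumed. We also prove uniqueness for
flows with a singular set of codimension four, and for smooth continuations
past a singular time.
\end{abstract}

\title{Complete Ricci flow spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section{Introduction}

Perelman expected his Ricci flow with surgery to converge to a canonical
flow through singularities \cite{Per02,Per03}. Kleiner and Lott constructed
such a flow from any compact Riemannian $3$-manifold \cite{KL17}, and Bamler
and Kleiner proved that it is determined by its initial condition
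\cite{BK22}.

The objects in these theorems, called {\em singular Ricci flows}, have
Perelman's structure theory built into their definition. They are required to
be pinched and noncollapsed, and to have canonical neighborhoods; see
Definition \ref{srf}. Thus uniqueness is known among flows whose singularities
are assumed in advance to be of the expected kind. Kleiner and Lott later
showed that it is enough to make the assumptions near the singularities
\cite[Theorem 1.3]{KL18}. In this paper we replace them by completeness.

In the next three statements, $\M$ is a Ricci flow spacetime whose initial
slice is a compact normalized Riemannian $3$-manifold, and whose scalar
curvature is bounded below on $\M_{\le T}$ for each $T<\infty$.

\begin{theorem} \label{t1}
The following are equivalent.
\begin{enumerate}
\item $\M$ is a singular Ricci flow.
\item Each $\M_{\le T}$ is complete in the metric
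$(1+|R|)\,g+(1+|R|)^2\,d\t^2$.
\item Each $\M_{\le T}$ is complete in the metric
$(1+|\Rm|)\,g+(1+|\Rm|)^2\,d\t^2$.
\end{enumerate}
\end{theorem}

That (1) implies (2) is \cite[Lemma 5.13]{KL17}, and (2) clearly implies (3).
The content of the theorem is that (3) implies (1). Combining it with
\cite{BK22,KL17} gives the following.

\begin{corollary} \label{c1}
For each initial condition there is, up to isometry, exactly one such
spacetime $\M$ that satisfies (3).
\end{corollary}

So Ricci flow through singularities has a definition that involves no
parameters and no singularity models, and that makes sense in every dimension.
The search for a notion of generalized solution beyond the three-dimensional
theory was proposed in the introduction to \cite{KL17}. Corollary \ref{c1} may
be compared with Topping's uniqueness theorem for instantaneously complete
flows on surfaces \cite{Top15}.

Another natural way to define a generalized solution is to ask for a small
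singular set, as in Bamler's theory of limit flows \cite{Bam20b}. Let $s(m)$
denote the regularity scale at $m\in\M_{\le T}$. We say that $\M$ is
$0$-complete if it is only incomplete where its curvature blows up. Both
notions are defined in Section \ref{sec2}.

\begin{theorem} \label{t2}
Suppose that $\M$ is $0$-complete, and that for each $T$ there is a $C<\infty$
such that $\vol\{m\in\M_{\le T}\,:\,s(m)\le r\}\le Cr^4$ for all $r\in(0,1]$.
Then $\M$ is a singular Ricci flow.
\end{theorem}

The next result can be stated in classical terms. Let $g(t)$, $t\in[0,T)$, be
a Ricci flow on a closed $3$-manifold that becomes singular at time $T$. Let
$\Omega$ be the open set on which the curvature stays bounded, and let $g(T)$
be the limit metric on $\Omega$. By a {\em smooth continuation} we mean a Ricci
flow $g'(t)$, $t\in(T,T']$, on a closed manifold $N$ containing $\Omega$ as an
open subset of full measure, such that $g'(t)\to g(T)$ smoothly on compact
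subsets of $\Omega$ as $t \to T$.

\begin{theorem} \label{t3}
A smooth continuation whose scalar curvature is bounded below agrees with the
singular Ricci flow starting from $g(0)$. In particular, on a given time
interval there is at most one such continuation.
\end{theorem}

Nothing is assumed here about the topology of $N$, the type of the singularity
or the growth of the curvature of $g'(t)$. Smooth continuations of rotationally
symmetric neckpinches were constructed by Angenent, Caputo and Knopf
\cite{ACK12}.

These theorems are special cases of Theorem \ref{main}. The difficulty in
proving it is that $\M$ is not known to be a limit of smooth flows, or of flows
with surgery. Singular points could lie in the immediate past of every singular
point, so the usual point selection arguments need not terminate. We use
instead a regularity theorem for weak solutions, in the spirit of \cite{CKN82}.
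Here is an informal version; see Proposition \ref{epsreg} for the precise one.

\begin{theorem} \label{t4}
If the average of the scalar curvature, with respect to the conjugate heat
kernel based at $x$, is small at one scale then the full curvature tensor at
$x$ is bounded at that scale.
\end{theorem}

The lower bound on $R$ cannot be omitted from Theorems \ref{t1} and \ref{t2}.
Without it one could add to $\M$ a closed hyperbolic manifold with the metric
$4(t-1)g_{hyp}$, $t>1$. We do not know whether completeness can be weakened to
properness of $R$. There is a local obstruction to this, coming from flows with
a varying cone angle along an edge; compare \cite{MRS15}.

We mention some related work. Haslhofer and Naber gave an analytic
characterization of Ricci flow \cite{HaN18}, and Choi and Haslhofer showed that
singular Ricci flows are weak solutions in that sense \cite{CH21}. The fine
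structure of limit flows and of singular Ricci flows is studied in
\cite{FL25,Li26}, and heat kernels on singular Ricci flows in \cite{Lai20}.
These papers derive properties of flows that are already known to be singular
Ricci flows or limits of smooth flows, while we go in the opposite direction.
For uniqueness of smooth flows from singular initial data under other
hypotheses, see \cite{FLS26}. Our methods owe much to the estimates for smooth
flows of Hein--Naber \cite{HeN14}, Bamler--Zhang \cite{BZ17} and Bamler
\cite{Bam20a,Bam20b}. That completeness as in (2) gives noncollapsing was shown
in \cite[Section 5]{KL18}.

The paper is organized as follows. Section \ref{sec2} has the definitions and
the statement of Theorem \ref{main}. In Section \ref{sec3} we prove entropy
monotonicity, in any dimension, and in Section \ref{sec4} we prove estimates
for the heat equation. Section \ref{sec5} describes the time slices at which
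the entropy is almost constant. In Section \ref{sec6} we prove Theorem
\ref{t4}. Section \ref{sec7} finishes the proofs of Theorems \ref{main} and
\ref{t1}, and Section \ref{sec8} has the proofs of Theorems \ref{t2} and
\ref{t3}.

\section{Notation and terminology} \label{sec2}

Our conventions are those of \cite{KL17,KL18}. In particular, manifolds are
orientable.

A {\em Ricci flow spacetime} consists of a manifold $\M$, a submersion
$\t:\M\to[0,\infty)$ with $\D\M=\t^{-1}(0)$, a vector field $\D_\t$ with
$\D_\t\t=1$, and a metric $g$ on $\ker d\t$ with
${\mathcal L}_{\D_\t}g=-2\ric$. We write $\M_t$, $\M_{[a,b]}$ and $\M_{\le T}$
for the preimages of $\{t\}$, $[a,b]$ and $[0,T]$. The integral curves of
$\D_\t$ are {\em worldlines}. The parabolic balls $P_\pm(m,r)$ are swept out
by the worldlines through the spatial ball $B(m,r)$ during a time $\pm r^2$.
They are {\em unscathed} if $B(m,r)$ is relatively compact and these worldlines
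exist for that long. When working in $\M_{\le T}$, we truncate parabolic balls
to the time interval $[0,T]$. The {\em regularity scale} $s(m)$ is the supremum
of the $r\le1$ for which both balls $P_\pm(m,r)$ are unscathed and have
$|\Rm|\le r^{-2}$. The measure on $\M$ is $\dvol\,dt$.

Extend $g$ to $T\M$ with $\D_\t$ in its kernel. For a positive continuous
function $\omega$, put
\[
g_\omega=\omega\,g+\omega^2\,d\t^2 .
\]
The quasiparabolic metric $g^{qp}$ of \cite{KL17} is uniformly equivalent to
$g_{1+|R|}$. Following \cite{BK22}, a spacetime is {\em $0$-complete} if every
path of finite $g_1$-length, along which $|\Rm|$ is bounded, has a limit.

In dimension three we denote the eigenvalues of the curvature operator by
$\lambda_1\le\lambda_2\le\lambda_3$, with $R=\lambda_1+\lambda_2+\lambda_3$. A
metric is {\em normalized} if $|\lambda_i|\le1$ and unit balls have at least
half of the Euclidean volume. On a compact manifold this can be arranged by
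scaling.

\begin{definition}[\cite{KL17}] \label{srf}
A Ricci flow spacetime whose initial slice is a compact normalized $3$-manifold
is a {\em singular Ricci flow} if the following hold on each $\M_{\le T}$.
\begin{enumerate}[(a)]
\item $R$ is bounded below and proper.
\item Wherever $X=-\lambda_1$ is positive,
$R\ge X\left(\log(X(1+\t))-3\right)$.
\item The flow is $\kappa$-noncollapsed below scale $\eps$ and satisfies the
$r$-canonical neighborhood assumption, as in
\cite[Appendices A.4, A.8]{KL17}. Here $\eps$ is a fixed small constant, and
$\kappa,r>0$ may depend on $T$.
\end{enumerate}
\end{definition}

The canonical neighborhood assumption holds for some $r$ if for every
$\eps'>0$, each point of $\M_{\le T}$ with sufficiently large scalar curvature
has a backward neighborhood that is $\eps'$-close, after rescaling, to one in a
$\kappa$-solution \cite[Section 59]{KL08}.

\begin{definition} \label{adm}
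A Ricci flow spacetime $\M$ of any dimension, with $\M_0$ compact, is
{\em admissible up to time $T$} if
\begin{enumerate}[(a)]
\item $R$ is bounded below on $\M_{\le T}$,
\item $\M_{\le T}$ is $0$-complete, and
\item there is a continuous function $F\ge0$ in $L^2(\M_{\le T})$ such that
$g_\omega$ is complete on $\M_{\le T}$, where $\omega=1+|\ric|+F$.
\end{enumerate}
\end{definition}

\begin{theorem} \label{main}
Suppose that $\M$ is admissible up to time $T$ and that $\M_0$ is a normalized
$3$-manifold. Then the conditions of Definition \ref{srf} hold on $\M_{\le T}$.
\end{theorem}

In dimension three, $|\ric|$ and $|\Rm|$ are comparable. Hence condition (3) of
Theorem \ref{t1} gives admissibility with $F=0$, and Theorem \ref{t1} follows
from Theorem \ref{main}.

In Sections \ref{sec3}--\ref{sec7} we fix a spacetime that is admissible up to
time $T$, and abbreviate $\M_{\le T}$ to $\M$. Constants $C$ and $c$ may depend
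on $\M$. We write $\Box=\D_\t-\Delta$. On tensors, $\D_\t$ is replaced by the
metric-compatible time derivative given by Uhlenbeck's trick.

\section{Heat kernels and entropy} \label{sec3}

In this section we extend Perelman's entropy monotonicity to $\M$. The point is
to arrange the calculation so that only first derivatives of cutoff functions
appear. Until further notice the time slices have arbitrary dimension $n$.

On the $j$-th connected component of $\M$, let $\rho$ be $j$ plus the
$g_\omega$-distance from a basepoint. Then $\rho$ is proper and locally
Lipschitz, with $|\nabla\rho|^2\le\omega$ and $|\D_\t\rho|\le\omega$. For a
function $\eta$, write $H(\eta)=|\nabla\eta|^2+|\D_\t\eta|$. The functions
$\eta_k=\max(0,\min(1,k-\rho))$ have compact support, equal one on any given
compact set for large $k$, and satisfy $H(\eta_k)\le2\omega$.

Let $K(x,y)$ be the minimal heat kernel of $\M$. It is the increasing limit of
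the Dirichlet heat kernels of an exhaustion of $\M$ by finite unions of
relatively compact product domains. Extended by zero to $\t(y)\ge\t(x)$, it is
smooth off the diagonal. It solves the heat equation in $x$ and the conjugate
heat equation $\D_\t u=-\Delta u+Ru$ in $y$, and it satisfies the reproduction
formula. Put $d\nu_{x,t}=K(x,\cdot)\dvol$ on $\M_t$, and
$\nu_{x,\t(x)}=\delta_x$. Suppose that $R\ge-R_0$, with $R_0 \ge 0$. The
following facts pass from the Dirichlet kernels, for which they are
consequences of the maximum principle, to the limit.
\begin{enumerate}[(i)]
\item $\int_{\M_t}K(x,y)\dvol(x)\le e^{R_0(t-\t(y))}$.
\item $K(x,\cdot)$ is bounded outside of each neighborhood of $x$. At time
$\t(x)-\tau$ it differs by $O(\tau^\infty)$, uniformly, from the Dirichlet
kernel of a product neighborhood of $x$.
\item If $U\ge0$ and $\Box U\ge0$ then
\[
\int U\,d\nu_{x,a}+\int_a^{\t(x)}\!\!\int\Box U\,d\nu_{x,t}\,dt\le U(x).
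\]
\end{enumerate}

We consider conjugate heat solutions $u$ on $\M_{\le t_0}$ of two kinds. Either
$u=K(x,\cdot)$ with $x\in\M_{t_0}$, or
$u=\int K(x,\cdot)\varphi^2(x)\dvol(x)$ with
$\varphi\in C^\infty_c(\M_{t_0})$ and $\int\varphi^2=1$. In the first case we
call $x$ the pole. Put $d\nu_t=u\dvol$ and $d\nu=d\nu_t\,dt$. On each component
of a time slice before $t_0$, the function $u$ is positive or identically zero.
Where it is positive, put $\phi=-\log u$ and $J=|\nabla\phi|^2$.

Since $\Box R=2|\ric|^2$, applying (iii) to $R+R_0$ shows that
$\ric\in L^2(\nu)$. By (ii), also $F\in L^2(\nu)$. Hence $\omega\in L^2(\nu)$
and
\begin{equation} \label{cutoff}
\lim_{k\to\infty}\int H(\eta_k)^2\,d\nu=0 .
\end{equation}

\begin{proposition} \label{fisher}
Each $\nu_t$ is a probability measure. Outside of any neighborhood of the pole,
$J$ and $\nabla^2\phi$ are in $L^2(\nu)$. The quantity
$\F(t)=\int(J+R)\,d\nu_t$ is finite for $t<t_0$, and
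\begin{equation} \label{Fmono}
\F(b)-\F(a)\ge2\int_{\M_{[a,b]}}|\ric+\nabla^2\phi|^2\,d\nu
\end{equation}
for $a<b<t_0$. For solutions of the second kind one can take $b=t_0$.
\end{proposition}

\begin{proof}
Suppose first that $u$ is any positive conjugate heat solution, defined near
the support of a compactly supported Lipschitz function $\eta$ with
$0\le\eta\le1$. From $\D_\t\phi=-\Delta\phi+J-R$, the Bochner formula and the
contracted Bianchi identity, one finds
\begin{gather*}
\D_\t(Ju\dvol)=\left(2|\ric+\nabla^2\phi|^2u-2|\ric|^2u-\Div Z\right)\dvol,\\
Z=\nabla(Ju)+4u\ric(\nabla\phi).
\end{gather*}
We have $|Z|\le Cu\sqrt J\,(|\nabla^2\phi|+J+|\ric|)$. On each time slice,
$\int\eta^4J^2u=\int u\Div(\eta^4J\nabla\phi)$, so Young's inequality gives
\begin{equation} \label{GN}
\int\eta^4J^2\,d\nu_t\le
C\int\left(\eta^4|\nabla^2\phi|^2+|\nabla\eta|^4\right)d\nu_t .
\end{equation}
Multiply the evolution equation by $\eta^4$ and integrate. For any $\delta>0$,
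the terms with a derivative of $\eta$ are bounded by
\[
\int\left(\delta\eta^4(|\nabla^2\phi|^2+J^2+|\ric|^2)
+C_\delta H(\eta)^2\right)d\nu .
\]
Using (\ref{GN}) and renaming $\delta$, we obtain
\begin{multline} \label{localF}
\int\eta^4J\,d\nu_a+(2-\delta)\int_{\M_{[a,b]}}\eta^4|\ric+\nabla^2\phi|^2\,d\nu\\
\le\int\eta^4J\,d\nu_b+
\int_{\M_{[a,b]}}\left((2+\delta)|\ric|^2+C_\delta H(\eta)^2\right)d\nu .
\end{multline}

This also holds if $u$ is only nonnegative. To see this, let $u_1$ be a
positive solution near the support of $\eta$, for example a finite sum of heat
kernels of a larger domain with poles off the support. Apply (\ref{localF}) to
$u+\eps u_1$ and let $\eps\to0$, using Fatou's lemma on the left and the
subadditivity of $|\nabla u|^2/u$ on the right.

Now take $b=t_0$ and $\eta=\chi\eta_k$. Here $\chi$ vanishes near the pole and
is one outside of a small neighborhood of it; if there is no pole then
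$\chi=1$. The first term on the right of (\ref{localF}) is zero in the first
case, and at most $4\int|\nabla\varphi|^2$ in the second. Letting $k\to\infty$
and using (\ref{cutoff}) and (\ref{GN}) gives the integrability statements.

It follows that
\[
\int\eta_k\,d\nu_b-\int\eta_k\,d\nu_a=
\int_{\M_{[a,b]}}(\D_\t\eta_k-\nabla\eta_k\cdot\nabla\phi)\,d\nu
\]
tends to zero. So the mass of $\nu_t$ is independent of $t$, and equals one.
Then (iii) and the reproduction formula give
\begin{equation} \label{Rmono}
\int R\,d\nu_a+2\int_{\M_{[a,b]}}|\ric|^2\,d\nu\le\int R\,d\nu_b .
\end{equation}
Finally, take $\eta=\eta_k$ in (\ref{localF}), let $k\to\infty$ and
$\delta\to0$, and add (\ref{Rmono}).
\end{proof}

Three facts follow at once. By (\ref{Rmono}), $R\ge\min_{\M_0}R$. By (i),
$\vol(\M_t)\le e^{R_0t}\vol(\M_0)$. Lastly, each $x$ is connected to $\M_0$
within $\M_{\le\t(x)}$, so for some $t_*>0$ the set $\M_{\le t_*}$ is the
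compact product $\M_0\times[0,t_*]$.

Put $\tau=t_1-t$, where $t_1=t_0$ if $u$ has a pole and $t_1\in(t_0,t_0+1]$
otherwise. Define $f$ by $u=(4\pi\tau)^{-n/2}e^{-f}$, and put
\[
\W=\tau\F+\int f\,d\nu_t-n,\qquad S=\ric+\nabla^2f-\frac{g}{2\tau}.
\]

\begin{corollary} \label{entropy}
We have
\begin{equation} \label{Wmono}
\W\big|_{t=b}-\W\big|_{t=a}\ge\int_{\M_{[a,b]}}2\tau|S|^2\,d\nu ,
\end{equation}
and $\W\ge-C$. If $u$ has a pole then $\F\le\frac{n}{2\tau}$ and $\W\le0$.
\end{corollary}

\begin{proof}
Away from the pole, $u$ is bounded and so $\phi\in L^2(\nu)$. Integrating
$\D_\t(u\log u\dvol)=((J+R)u-\Delta(u\log u))\dvol$ against $\eta_k$, and
treating the zeros of $u$ as before, gives
$\frac{d}{dt}\int\phi\,d\nu_t=-\F$. The same cutoffs show that
$\int\Delta\phi\,d\nu_t=\int J\,d\nu_t$ for almost all $t$. With these two
identities, (\ref{Wmono}) follows from (\ref{Fmono}). The lower bound on $\W$
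then comes from the logarithmic Sobolev inequality on the compact manifold
$\M_0$.

By (\ref{Fmono}) and the Cauchy--Schwarz inequality,
$\F(b)-\F(a)\ge\frac2n\int_a^b\F^2\,dt$. As $\F$ is finite for all $t<t_0$, we
get $\F\le\frac{n}{2(t_0-t)}$. By (ii), the volume bound and the local
asymptotics of the heat kernel, $\int f\,d\nu_t\to\frac n2$ as $t\to t_0$.
Hence $\W\le0$.
\end{proof}

From now on $n=3$ and $\M_0$ is normalized, so $\tR=R+3$ is nonnegative. When
we rescale the flow, we rescale $\tR$ as a curvature. Put
\[
\av{U}_{x,\tau}=\int U\,d\nu_{x,\t(x)-\tau},\qquad
\Theta_x(\tau)=\tau\av{\tR}_{x,\tau},
\]
and let $\W_x(\tau)$ be the entropy of $K(x,\cdot)$ at time $\t(x)-\tau$. It
is nonincreasing in $\tau$, with values in $[-C,0]$. The function
$\av{\tR}_{x,\tau}$ is also nonincreasing in $\tau$, and
\begin{equation} \label{Theta}
\av{\tR}_{x,\tau}\le\min\left(\tR(x),\frac C\tau\right),\qquad
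\int_\tau^{\t(x)}\av{|\Rm|^2}_{x,\sigma}\,d\sigma\le C\av{\tR}_{x,\tau}.
\end{equation}

\begin{lemma} \label{noncollapse}
There is a $\kappa>0$ with the following property. If $r\le1$, the ball
$B(p,r)$ is relatively compact and $r\int_{B(p,r)}|\Rm|^2\le1$, then
$\vol B(p,r)\ge\kappa r^3$.
\end{lemma}

\begin{proof}
Let $\varphi$ be a test function on a time slice with $\int\varphi^2=1$, whose
support has small volume $V$. By Jensen's inequality,
$-\int\varphi^2\log\varphi^2\le\log V$. The bound $\W\ge-C$, with $\tau$ a
large multiple of $V^{2/3}$, then gives
$\int(4|\nabla\varphi|^2+R\varphi^2)\ge cV^{-2/3}$. Put
$v(r)=r^{-3}\vol B(p,r)$, and let $\varphi$ be a multiple of a cutoff function
for $B(p,r/2)\subset B(p,r)$. If $v(r)$ is small, we find
\[
v(r/2)\le C\left(v(r)^{5/3}+v(r)^{7/6}\right)\le\tfrac12v(r).
\]
The hypotheses pass to smaller balls. Hence $v(2^{-j}r)\to0$, which is
impossible on a smooth manifold.
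\end{proof}

In particular, a relatively compact ball of radius $r\le1$ with
$|\Rm|\le r^{-2}$ has volume at least $\min(1,\kappa)r^3$. This is the
noncollapsing in Definition \ref{srf}.

\section{Gradient and Hessian estimates} \label{sec4}

In this section we estimate solutions of the heat equation on $\M$. Nothing is
known yet about the growth of their derivatives near the singularities. We show
that the Bernstein method supplies its own integrability.

Fix $x\in\M$, write $\nu_t=\nu_{x,t}$, and let $a<b\le\t(x)$. Integrals with
respect to $\nu$ are taken over $\M_{[a,b]}$.

\begin{lemma} \label{testing}
Let $B$ be a smooth function on $\M_{[a,b]}$.
\begin{enumerate}
\item Suppose that $B\in L^2(\nu)$ and $\nabla B\in L^{4/3}(\nu)$. Then
\[
\int B\,d\nu_b-\int B\,d\nu_a=\int\Box B\,d\nu ,
\]
provided that the integrands are integrable. If $B\ge0$, it is enough that
$B\in L^1(\nu_a)$ and $(\Box B)_+\in L^1(\nu)$.
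\item Let $\zeta$ be smooth, with $0\le\zeta\le1$ and
$|\nabla\zeta|^2+|\Box\zeta|\le L$. Suppose that $B,P,Q\ge0$, and that wherever
$\zeta>0$ we have
\[
\Box B\le P-Q,\qquad B^2+|\nabla B|^{4/3}\le C_0Q .
\]
Then, with $C=C(C_0)$,
\[
\int\zeta^4B\,d\nu_b+\frac12\int\zeta^4Q\,d\nu\le
\int\zeta^4B\,d\nu_a+\int P\,d\nu+CL^2(b-a).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Integration by parts gives
\begin{gather*}
\int\eta_k^4B\,d\nu_b-\int\eta_k^4B\,d\nu_a=\int\eta_k^4\,\Box B\,d\nu+E_k,\\
|E_k|\le4\int\eta_k^3\left(|\D_\t\eta_k||B|+
|\nabla\eta_k|\,(|\nabla B|+|B|\sqrt J)\right)d\nu .
\end{gather*}
By Young's inequality, for any $\delta>0$,
\[
|E_k|\le\delta\int\eta_k^4(B^2+|\nabla B|^{4/3})\,d\nu+
C_\delta\int_{\{\rho\ge k-1\}}(H(\eta_k)^2+J^2)\,d\nu .
\]
The last integral tends to zero, by (\ref{cutoff}) and Proposition
\ref{fisher}. This proves (1). For (2), put $B'=\zeta^4B$. Young's inequality
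gives
\[
\Box B'\le P-\tfrac34\zeta^4Q+CL^2,\qquad
(B')^2+|\nabla B'|^{4/3}\le C\zeta^4Q+CL^2 .
\]
Apply the preceding formulas to $B'$ with $\delta$ small, and let $k\to\infty$.
\end{proof}

The {\em heat extension} of a function $w_0$ on $\M_a$ is
$w(y)=\int w_0\,d\nu_{y,a}$. It satisfies $\Box w=0$.

\begin{proposition} \label{heat}
Let $w$ be the heat extension of a bounded function $w_0$ on $\M_a$.
\begin{enumerate}
\item $|\nabla w|^2\le C(\t-a)^{-1}\sup|w_0|^2$.
\item If $w_0$ is smooth and $\nabla w_0\in L^2(\nu_a)$ then
\[
\int|\nabla w|^2\,d\nu_b+2\int|\nabla^2w|^2\,d\nu=\int|\nabla w_0|^2\,d\nu_a .
\]
\item If $|\nabla w|\le1$ then $h=\nabla^2w$ satisfies
$|h|^2\le C(\tR+(\t-a)^{-1})$. For $a<a'<b$, it also satisfies
\[
\int_{\M_{[a',b]}}(|h|^4+|\nabla h|^2)\,d\nu\le
C\int|h|^2\,d\nu_{a'}+C\int_{\M_{[a',b]}}|\Rm|^2\,d\nu .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Recall that $\Box\nabla w=0$ and $\Box h=\Rm*h$. Let $U$ be $w$ or $\nabla w$,
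scaled so that $|U|\le1$, and put
\[
V=\nabla U,\qquad B=(16+|U|^2)|V|^2,\qquad Q=|V|^4+|\nabla V|^2 .
\]
Then $B^2+|\nabla B|^{4/3}\le CQ$ and
\[
\Box B\le-2|V|^4-32|\nabla V|^2+8|V|^2|\nabla V|+C|\Rm||V|^2
\le C|\Rm|^2-Q .
\]
The curvature terms are absent when $U=w$.

Apply Lemma \ref{testing}(2) with $b=\t(x)$, and with $\zeta$ a function of
time that vanishes near $a$. This gives (1) and, in view of (\ref{Theta}), the
pointwise bound in (3). Taking $\zeta=1$ gives the integral bound in (3). In
the setting of (2) it shows that $\nabla w\in L^4(\nu)$ and $h\in L^2(\nu)$. So
Lemma \ref{testing}(1) applies to $|\nabla w|^2$, and (2) follows.
\end{proof}

We record some consequences. By (2) and approximation, heat extension preserves
Lipschitz bounds. Lemma \ref{testing}(1), applied to $w^2$ with
$\tau=\t(x)-a$, gives
\begin{equation} \label{poincare}
\av{w_0^2}_{x,\tau}-\av{w_0}_{x,\tau}^2=
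2\int_0^\tau\av{|\nabla w|^2}_{x,\sigma}\,d\sigma
\le2\tau\av{|\nabla w_0|^2}_{x,\tau}.
\end{equation}
This is the Poincar\'e inequality of \cite{HeN14}. It extends to unbounded
functions by truncation. If $|\nabla w|\le1$ and $w(x)=0$ then
$\Box w^{2k}\ge-C_kw^{2k-2}$, so by induction
\begin{equation} \label{moments}
\av{w^{2k}}_{x,\sigma}\le C_k\sigma^k .
\end{equation}
Finally, in the setting of (3) we can apply Lemma \ref{testing}(1) to
$\sqrt{|h|^2+\eps}$ and let $\eps\to0$. For $0\le\sigma<\sigma'<\t(x)-a$, this
gives
\begin{equation} \label{kato}
\av{|h|}_{x,\sigma}\le\av{|h|}_{x,\sigma'}+
C\int_\sigma^{\sigma'}\av{|\Rm||h|}_{x,s}\,ds .
\end{equation}

\section{Approximate shrinking solitons} \label{sec5}

In this section we show that at a scale where the entropy is almost constant, a
suitable time slice is close to a smooth complete soliton. The reason is that
on a $3$-manifold, an $L^2$ curvature bound is subcritical. The main
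consequence is Corollary \ref{flat}, which will be used in Section \ref{sec6}.

\begin{proposition} \label{soliton}
Suppose that $\tau_i\to0$, $2\tau_i\le\t(x_i)$ and
$\W_{x_i}(\tau_i)-\W_{x_i}(2\tau_i)\to0$. After passing to a subsequence, there
are $\sigma_i\in[\tau_i,2\tau_i]$ and $p_i\in\M_{\t(x_i)-\sigma_i}$ such that
$(\M_{\t(x_i)-\sigma_i},\sigma_i^{-1}g,p_i)$ converges, in $C^0_{loc}$ and
weakly in $W^{2,2}_{loc}$, to a complete gradient shrinking soliton
$(N,g,f,p)$. The rescaled heat kernels converge locally uniformly to
$(4\pi)^{-3/2}e^{-f}$, which has integral one. Moreover, either
\begin{enumerate}[(a)]
\item $N=\R^3$, $\Theta_{x_i}(\sigma_i)\to0$ and $\W_{x_i}(\sigma_i)\to0$, or
\item $N$ has constant scalar curvature $R_N\ge1$,
$\Theta_{x_i}(\sigma_i)\to R_N$ and $\lim\W_{x_i}(\sigma_i)<0$.
\end{enumerate}
\end{proposition}

\begin{proof}
By (\ref{Wmono}), (\ref{Theta}) and (\ref{GN}), we can choose $\sigma_i$ so
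that on the rescaled slice, with $u$ the rescaled heat kernel,
\begin{equation} \label{slice}
\int|S|^2u\to0,\qquad
\int(|\Rm|^2+|\nabla^2f|^2+|\nabla f|^4)\,u\le C,
\end{equation}
and $\int|\nabla\rho|^4u<\infty$. The last bound need not be uniform in $i$.

{\em Step 1. The geometry is controlled where $u$ is not small.}
Let $r(q)$ be the supremum of the $r\le1$ for which $B(q,r)$ is relatively
compact and $r\int_{B(q,r)}|\Rm|^2\le1$. This is a positive $1$-Lipschitz
function on the slice. By Lemma \ref{noncollapse}, the balls inside $B(q,r(q))$
have volume ratio at least $\kappa$. The harmonic radius estimate under
integral curvature bounds \cite[Section 3]{And97}, \cite[Section 5]{Pet97} then
gives harmonic coordinates on $B(q,c\,r(q))$, in which
$\frac12\le(g_{jk})\le2$ and $g_{jk}$ has scale-invariant $W^{2,2}$ bounds. By
(\ref{slice}), $\int|\nabla u^{1/4}|^4\le C$. So by Morrey's inequality,
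$u^{1/4}$ is uniformly $\frac14$-H\"older on these balls.

We claim that for each $a>0$ there is an $r_a>0$, independent of $i$, such that
$r(q)\ge r_a$ whenever $u(q)\ge a$.

Suppose that $u(q)\ge a/2$ and that $r=r(q)$ is small in terms of $a$. If
$r(\cdot)>r/2$ on $B(q,3r)$ then $B(q,2r)$ is relatively compact and $u\ge a/4$
on it. Hence $2r\int_{B(q,2r)}|\Rm|^2\le Cr/a<1$, contrary to the definition of
$r(q)$. So there is a path of length less than $3r$, along which
$r(\cdot)\ge r/2$, from $q$ to a point $q'$ with $r(q')=r/2$. It is covered by
a bounded number of coordinate balls, on which $u\ge a/4$. Morrey's inequality
gives
\[
|u^{1/4}(q')-u^{1/4}(q)|\le Cr^{1/4},\qquad
|\rho(q')-\rho(q)|\le C(i,a)\,r^{1/4}.
\]
If $u(q)\ge a$ and $r(q)$ is small enough, the first inequality lets us repeat
this step forever. We obtain a sequence in the $i$-th slice along which $\rho$
is bounded and $r(\cdot)$ tends to zero. Since $\rho$ is proper, this is
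impossible. The claim follows.

{\em Step 2. The limit.}
As $\W\le0$ and $R\ge-o(1)$, we have $\int fu\le C$. Choose $p_i$ with
$f(p_i)\le C$. Pass to a subsequence for which $\inf_{B(p_i,d)}u$ converges for
each rational $d$, and let $D$ be the supremum of the $d$ for which the limit
is positive. By Step 1, $D>0$. For $d<D$, the function $u$ is also bounded
above on $B(p_i,d)$, since it is uniformly H\"older and $\int u=1$. By Step 1
and (\ref{slice}), a subsequence of the pairs $(g,f)$ converges on the balls of
radius $D$, in $C^0_{loc}$ and weakly in $W^{2,2}_{loc}$. The limit satisfies
$\ric+\nabla^2f=\frac12g$ and $R\ge0$. The identity
\[
\nabla(2\Delta f-|\nabla f|^2+R+f)=2\Div S-2S(\nabla f)
\]
passes to the limit in the sense of distributions. Together with
$R+\Delta f=\frac32$, it gives
\[
\Delta f=|\nabla f|^2-f+\const,\qquad R+|\nabla f|^2=f+\const
\]
By the first equation, the soliton equation and elliptic regularity in harmonic
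coordinates, the limit is smooth. If $D$ were finite then the second equation
would bound $f$ on the whole limit ball, and Step 1 would allow us to increase
$D$. Hence $D=\infty$ and the limit is complete.

{\em Step 3. No mass is lost.}
The balls $B(p_i,1)$ carry a definite amount of the measure $u\dvol$. Applying
(\ref{poincare}) to truncations of $d(p_i,\cdot)$ and $f$ shows that both are
bounded in $L^2(u\dvol)$. By (\ref{slice}), so are $R$ and $|\nabla f|^2$.
Hence the total mass, $\Theta$ and $\W$ converge to the corresponding
quantities on $N$.

A complete three-dimensional gradient shrinking soliton is $\R^3$, or a finite
quotient of the round $S^2\times\R$ or $S^3$ \cite{CCZ08}. The scalar
curvatures are $0$, $1$ and $\frac32$. The entropy is zero for $\R^3$ and
negative otherwise.
\end{proof}

For a solution $w=(w^1,w^2,w^3)$ of the heat equation, put
\[
G^{jk}=\nabla w^j\cdot\nabla w^k,\qquad z=3-\tr G,\qquad h=\nabla^2w .
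\]
Then $\Box G^{jk}=-2h^j\cdot h^k$ and $\Box z=2|h|^2$.

\begin{corollary} \label{flat}
There is a $C_1 \ge 1$, and for each $\delta \in (0,1)$ there is an $\eps>0$,
with the following property. Suppose that $\tau\le\eps\,\t(y)$ and
$\Theta_y(\tau)\le\eps$. Then for every $\ell\in(0,\tau]$, we have
$\Theta_y(\ell)\le\delta$. Furthermore, there is a bounded $\R^3$-valued heat
extension $w$, starting from a time before $\t(y)-\ell$, such that
\begin{equation} \label{wbounds}
G\le I,\qquad|h|^2\le C\left(\tR+\frac\delta\ell\right)
\end{equation}
at times after $\t(y)-\ell$, and such that for $0\le\sigma\le\ell$,
\begin{equation} \label{drift}
\av{z}_{y,\sigma}\le C_1\delta+C_1\int_\sigma^\ell\Theta_y(s)\,\frac{ds}{s}.
\end{equation}
\end{corollary}

\begin{proof}
Fix $\delta$, and consider a sequence $(y_i,\tau_i,\ell_i)$ as in the statement
with $\eps_i\to0$. It suffices to prove the conclusion along a subsequence.
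Since $\W_{y_i}$ is monotone and bounded, Proposition \ref{soliton} applies at
some scale between $\eps_i^{-1/4}\tau_i$ and $\eps_i^{-1/2}\tau_i$. At such
scales $\Theta_{y_i}\le2\eps_i^{1/2}$, so we are in case (a). By monotonicity,
$\W_{y_i}\to0$ uniformly on $(0,\eps_i^{-1/4}\tau_i]$. Thus Proposition
\ref{soliton} applies at any scales that are $O(\tau_i)$, and gives case (a).

Using a scale $\sigma_i\in[\ell_i/2,\ell_i]$, we get
$\Theta_{y_i}(\ell_i)\le2\Theta_{y_i}(\sigma_i)\to0$.

Next use a scale $\sigma_i\in[2\ell_i/\delta,4\ell_i/\delta]$, and rescale so
that $\sigma_i=1$. The limit measure is a Gaussian on $\R^3$ of total variance
$6$. By cutting off the Euclidean coordinates, we obtain smooth compactly
supported $1$-Lipschitz maps from the slices to $\R^3$ whose variances tend to
$6$. Let $w$ be the heat extension. Proposition \ref{heat} gives
(\ref{wbounds}). By the equality in (\ref{poincare}),
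$\int_0^1\av{z}_{y_i,s}\,ds\to0$. As $\av{z}_{y_i,s}$ is nonnegative and
nonincreasing in $s$, we have $\av{z}_{y_i,\ell_i}\le\delta$ for large $i$. Now
(\ref{drift}) follows from $\Box z=2|h|^2$, (\ref{wbounds}) and Lemma
\ref{testing}(1).
\end{proof}

\section{Curvature estimates} \label{sec6}

In this section we prove the following form of Theorem \ref{t4}. We then deduce
that the scalar curvature controls the local geometry of $\M$.

\begin{proposition} \label{epsreg}
There are $\eps>0$ and $C<\infty$ such that if $\tau\le\eps\,\t(x)$ and
$\Theta_x(\tau)\le\eps$ then $|\Rm|(x)\le C\tau^{-1}$.
\end{proposition}

We first describe the idea. By Corollary \ref{flat}, $\Theta$ is small at all
smaller scales. This does not rule out a singularity at which $\Theta$ tends to
zero slowly, so we must prove decay at a power rate. In terms of the
approximate coordinates $w$, the scalar curvature is a divergence of
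Christoffel symbols, up to quadratic terms. The Christoffel symbols solve the
heat equation, again up to quadratic terms. Hence the average of $R$ is almost
conserved, which means that $\Theta$ decays almost linearly. Once we have
decay, $w$ is an actual coordinate system and the Bernstein method bounds the
curvature.

Given $x$ and $\tau$ as in the proposition, translate time and rescale so that
$\t(x)=0$ and $\tau=1$. On $\M_{[-1/2,0]}$, put
\[
\psi(y)=2\eps+\t(y)-\int\tR\,d\nu_{y,-1},\qquad\ell(y)=\psi(y)^2 .
\]
Then $\psi(x)\ge\eps$ and $\Box\psi=1$. By (\ref{Theta}) and Proposition
\ref{heat}(1), $|\nabla\psi|\le C$. At each point where $\psi>0$, Corollary
\ref{flat} applies with a constant $\delta$ that tends to zero with $\eps$. Put
$\beta=\frac{1}{10C_1}$.

\begin{lemma} \label{decay}
If $\eps$ is sufficiently small then whenever $\psi(y)>0$ and
$0<\sigma\le\ell(y)$, we have
$\Theta_y(\sigma)\le\beta\,(\sigma/\ell(y))^{3/4}$.
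\end{lemma}

\begin{proof}
For $\mu\in(0,1]$, put $p_\mu(s)=s^{3/4}+\mu s^{-1}$ and
\[
M(\mu)=\sup\left\{\frac{\Theta_y(\sigma)}{p_\mu(\sigma/\ell(y))}\;:\;
\psi(y)>0,\ 0<\sigma\le\ell(y)\right\}.
\]
The function $M$ is finite and continuous, and $M(1)\le\delta<\beta$. If
$M(\mu)<\beta$ for all $\mu$ then the lemma follows by letting $\mu\to0$.

Suppose, then, that there is a sequence of examples with $\eps\to0$, in each of
which $M(\mu)=\beta$ for some $\mu$. We suppress the index of the sequence, and
$o(\cdot)$ refers to it. Choose $(y,\sigma)$ for which the ratio is at least
$\beta/2$, and put $\theta=\Theta_y(\sigma)$. Then $\theta\le\delta\to0$.
Translate and rescale again, so that $\t(y)=0$ and $\sigma=1$. Let $\ell$ be
the value of $\ell(y)$ in the new units. By our choice,
\begin{equation} \label{choice}
\beta\left(\ell^{-3/4}+\mu\ell\right)\le2\theta .
\end{equation}
In particular $\ell^{-1}\le C\theta^{4/3}$. The constant $\tR-R$ is now at most
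$C\ell^{-1}$.

Write $\av{\cdot}_s=\av{\cdot}_{y,s}$. Fix a large number $\Lambda$. Let $\nu$
be the measure $d\nu_{y,t}\,dt$ on $\M_{[-\Lambda,-1/2]}$, and let
$\|\cdot\|_q$ be the $L^q(\nu)$ norm. Constants that depend on $\Lambda$ are
written $C_\Lambda$.

{\em Step 1. Higher integrability.}
Let ${\mathcal B}$ be the set where $\psi/\psi(y)\notin[\frac12,2]$. In the new
units, $\psi/\psi(y)$ has gradient at most $C\ell^{-1/2}$, and
$\Box(\psi/\psi(y))$ is a constant between $0$ and $\ell^{-1}$. So by
(\ref{moments}), $\nu({\mathcal B})\le C_\Lambda\ell^{-2}$. For
$y'\notin{\mathcal B}$ and $s\le\ell/4$, the definition of $M(\mu)$ and
(\ref{choice}) give
\begin{equation} \label{worst}
\av{\tR}_{y',s}\le8\theta\max(s^{-1/4},s^{-2}).
\end{equation}
By (\ref{Theta}), $\|\Rm\|_2^2\le C\theta$. H\"older's inequality then gives
$\|\tR\,1_{\mathcal B}\|_{4/3}\le C_\Lambda\theta^{1/2}\ell^{-1/2}
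\le C_\Lambda\theta$.

For $a\in(0,1]$, put $R_a(y')=\av{\tR}_{y',a}$. Then $R_a\le\tR$ everywhere,
and $R_a\le8\theta a^{-2}$ off ${\mathcal B}$. By the reproduction formula,
\[
\int(\tR-R_a)\,d\nu=\int_{1/2}^\Lambda\left(\av{\tR}_s-\av{\tR}_{s+a}\right)ds
\le a\av{\tR}_{1/2}\le32a\theta .
\]
Hence $\nu(\{\tR>16\theta a^{-2}\}-{\mathcal B})\le4a^3$. This is a weak
$L^{3/2}$ bound on $\tR/\theta$ off ${\mathcal B}$. We conclude that
\begin{equation} \label{higher}
\|\tR\|_{4/3}\le C_\Lambda\theta .
\end{equation}

{\em Step 2. The coordinates are almost affine.}
Take $w$ from Corollary \ref{flat}, at the point $y$ and the scale $\ell$. By
(\ref{drift}) and (\ref{choice}),
\[
\av{z}_1\le C_1\delta+C_1\beta\left(\tfrac43+\mu\ell\right)\le\tfrac14
\]
far enough along the sequence. So $\frac34I\le\av{G}_1\le I$. After composing
$w$ with an affine map, we can assume that $w(y)=0$ and $\av{G}_1=I$, while
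$|\nabla w|\le C$ and $|h|^2\le C(\tR+\ell^{-1})$. Put
$Q=|\Rm|^2+|\nabla h|^2+|h|^4$. From (\ref{higher}), (\ref{worst}) and
Proposition \ref{heat}(3),
\begin{equation} \label{Qbound}
\|h\|_{8/3}^2\le C_\Lambda\theta,\qquad\|Q\|_1\le C\theta .
\end{equation}
These estimates hold with any fixed $\Lambda'>\Lambda$ in place of $\Lambda$.
So for $s\in[\frac12,\Lambda]$, (\ref{kato}) and (\ref{worst}) give
\[
\av{|h|}_s\le
C\left((\Lambda')^{-1/4}\theta+\ell^{-1}\right)^{1/2}+C_{\Lambda'}\theta .
\]
As $\Lambda'$ is arbitrary, $\|h\|_1=o(\sqrt\theta)$. Interpolating with
(\ref{Qbound}) gives the first of the estimates
\begin{equation} \label{small}
\|h\|_{5/2}=o(\sqrt\theta),\qquad\|G-I\|_2=o(\sqrt\theta).
\end{equation}
The second follows from (\ref{poincare}), since $|\nabla G|\le C|h|$ and
$|\av{G}_s-I|\le C\|h\|_2^2$.

{\em Step 3. The average of $R$ is almost conserved.}
Put $e_j=\nabla w^j$, and define functions
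\[
\Gamma_k=\sum_j\left(h^j(e_j,e_k)-h^k(e_j,e_j)\right).
\]
By the Ricci identity,
\[
\sum_ke_k\cdot\nabla\Gamma_k=\sum_{j,k}g(\Rm(e_k,e_j)e_j,e_k)+O(|h|^2).
\]
The tensor $\sum_je_j\otimes e_j$ has the same eigenvalues as $G$. Hence
\begin{equation} \label{Rdiv}
R=\sum_ke_k\cdot\nabla\Gamma_k+E,\qquad|E|\le C\left(|G-I||\Rm|+|h|^2\right).
\end{equation}
We also have $|\Gamma|^4+|\nabla\Gamma|^2\le CQ$ and
$|\Box\Gamma|\le C|h|\sqrt Q$. By (\ref{Qbound}) and (\ref{small}),
\begin{equation} \label{errors}
\|E\|_1=o(\theta),\qquad\|\Box\Gamma\|_{10/9}=o(\theta).
\end{equation}
Choose $s_*\in[\Lambda/2,\Lambda]$ with $\av{Q}_{s_*}\le C\theta$ and
$\av{|E|}_{s_*}=o(\theta)$. Write $\Gamma=\Gamma^0+\Gamma^1$, where $\Gamma^0$
is the heat extension of $\Gamma$ from time $-s_*$. It exists because
$|\Gamma|^2\le C(\tR+1)$, and Proposition \ref{heat}(2) holds for it by
truncation. So $\nabla^2\Gamma^0$ has $L^2(\nu)$ norm at most $C\sqrt\theta$ on
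$\M_{[-s_*,-1/2]}$. Since
$\Box(e_k\cdot\nabla\Gamma_k^0)=-2h^k\cdot\nabla^2\Gamma_k^0$, Lemma
\ref{testing}(1) and (\ref{small}) give
\begin{equation} \label{gamma0}
\av{e_k\cdot\nabla\Gamma_k^0}_s=\av{e_k\cdot\nabla\Gamma_k}_{s_*}+o(\theta),
\end{equation}
uniformly for $s\in[\frac12,1]$.

By Proposition \ref{heat}(3), Lemma \ref{testing}(1) applies to $\Gamma$ with
any basepoint $y'$. It gives
$\Gamma^1(y')=\int_{-s_*}^{\t(y')}\int\Box\Gamma\,d\nu_{y',t}\,dt$. By Jensen's
inequality and (\ref{errors}), the $L^{10/9}(\nu_{y,-s})$ norm of $\Gamma^1$ is
$o(\theta)$ for $s\in[\frac12,1]$. By (\ref{moments}), $w$ is bounded in every
$L^q(\nu_{y,-s})$ with $q<\infty$. Since $\Gamma^1\in L^4$ and
$\nabla\Gamma^1\in L^2$, we can apply Lemma \ref{testing}(1) to
$w^k\Gamma_k^1$. This gives
\begin{multline} \label{gamma1}
2\int_{1/2}^1\av{e_k\cdot\nabla\Gamma_k^1}_s\,ds\\
=\int_{1/2}^1\av{w^k\,\Box\Gamma_k}_s\,ds+\av{w^k\Gamma_k^1}_1
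-\av{w^k\Gamma_k^1}_{1/2}=o(\theta).
\end{multline}
Combining (\ref{Rdiv}), (\ref{errors}), (\ref{gamma0}) and (\ref{gamma1}), and
then using (\ref{worst}), we obtain
\[
\theta=\av{\tR}_1\le2\int_{1/2}^1\av{\tR}_s\,ds=\av{\tR}_{s_*}+o(\theta)
\le8(\Lambda/2)^{-1/4}\theta+o(\theta).
\]
For large $\Lambda$ this is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{epsreg}]
Fix $\eps$ so that Lemma \ref{decay} holds and $C_1\delta\le\frac1{10}$.
Constants may now depend on $\eps$. We use the units in which $\t(x)=0$ and
$\tau=1$. Take $w$ from Corollary \ref{flat}, at the point $x$ and the scale
$\ell(x)\ge\eps^2$. By (\ref{drift}) and Lemma \ref{decay}, $z(x)\le\frac14$.

Let ${\mathcal U}$ be the set where $\psi>\eps/2$ and $\t>-\eps^2/2$. For
$y\in{\mathcal U}$ and $\sigma\le\eps^2/4$, Lemma \ref{decay}, (\ref{wbounds})
and (\ref{Theta}) give
\[
\av{|h|^2}_{y,\sigma}\le C\sigma^{-1/4},\qquad
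\int_{\sigma/2}^\sigma\av{|\Rm|^2}_{y,s}\,ds\le C\sigma^{-1/4}.
\]
Hence $\int_{\sigma/2}^\sigma\av{|\Rm||h|}_{y,s}\,ds\le C\sigma^{1/4}$. Summing
over dyadic scales in (\ref{kato}) shows that $|h|\le C$ on ${\mathcal U}$.

In particular $\nabla z$ and $\Box z$ are bounded on ${\mathcal U}$. By
multiplying cutoff functions of $\psi$, $\t$ and $z$, we obtain a function
$\zeta$ with $\zeta(x)=1$ and $|\nabla\zeta|^2+|\Box\zeta|\le C$, which
vanishes outside of ${\mathcal U}\cap\{z<\frac12\}$. On this set
$G\ge\frac12I$, so the Ricci identity gives $|\Rm|\le C|\nabla h|$. Therefore,
on this set,
\[
\Box|h|^2\le C-|\nabla h|^2,\qquad
\Box|\Rm|^2\le C|\Rm|^3-2|\nabla\Rm|^2 .
\]
Put $B=(A+|h|^2)|\Rm|^2$ and $Q=c\,(|\nabla h|^2|\Rm|^2+|\nabla\Rm|^2)$. If $A$
is large and $c$ is small then $\Box B\le C-Q$ and
$B^2+|\nabla B|^{4/3}\le CQ$ wherever $\zeta>0$. Lemma \ref{testing}(2) gives
$B(x)\le C$.
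\end{proof}

\begin{corollary} \label{local}
There is a $c>0$ such that $s(x)\ge c\,(1+\tR(x))^{-1/2}$ for all $x\in\M$.
Consequently
\begin{equation} \label{shi}
|\nabla^k\Rm|\le C_k(1+\tR)^{1+k/2},\qquad|\D_\t R|\le C(1+\tR)^2,
\end{equation}
the metric $g^{qp}$ is complete, and $R$ is proper.
\end{corollary}

\begin{proof}
By compactness we can assume that $\t(x)\ge t_*$. Put $\tau=c'/(1+\tR(x))$,
where $c'=\frac\eps4\min(1,t_*)$. For $|\t(y)-\t(x)|\le\tau/2$, put
\[
U(y)=\tau\int\tR\,d\nu_{y,\t(x)-\tau}.
\]
Then $U(x)\le\eps/4$. By (\ref{Theta}) and Proposition \ref{heat},
\[
|\nabla U|\le C\tau^{-1/2},\qquad
|\D_\t U|=|\Delta U|\le C\tau^{-1/2}(\tR+\tau^{-1})^{1/2}.
\]
Wherever $U\le\eps/2$, Proposition \ref{epsreg} gives $|\Rm|\le C/\tau$, and
hence $|\D_\t U|\le C/\tau$. So $U$ stays below $\eps/2$ along geodesics of
length $c\sqrt\tau$ from $x$, and then along worldlines for a time $c^2\tau$.
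By $0$-completeness these geodesics and worldlines exist. This bounds $s(x)$
from below.

Shi's estimates now give (\ref{shi}). The $g^{qp}$-balls of a fixed small
radius are relatively compact, so $g^{qp}$ is complete. By Lemma
\ref{noncollapse}, those centered in a given sublevel set of $R$ have spacetime
volume bounded below. As $\M$ has finite volume, the sublevel set is totally
bounded, and so it is compact.
\end{proof}

\section{Pinching and canonical neighborhoods} \label{sec7}

In this section we finish the proof of Theorem \ref{main}. Condition (a) of
Definition \ref{srf} is in Corollary \ref{local}, and the noncollapsing follows
from Lemma \ref{noncollapse}. We obtain the pinching from a family of linear
inequalities, as in Chen's work on complete flows \cite{Che09}.

\begin{proposition} \label{pinching}
Condition (b) of Definition \ref{srf} holds on $\M$.
\end{proposition}

\begin{proof}
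Let a dot denote the derivative along Hamilton's ODE,
$\dot\lambda_1=\lambda_1^2+\lambda_2\lambda_3$ and its permutations. Suppose
that $X=-\lambda_1>0$. Then $\dot R=\frac12(R^2+\sum\lambda_i^2)\ge\frac12X^2$.
As in \cite{Ham99},
\[
X\dot R-(R+X)\dot X-X^3=
X(\lambda_2^2+\lambda_2\lambda_3+\lambda_3^2)
+\lambda_2\lambda_3(\lambda_2+\lambda_3)\ge0 .
\]
(If $\lambda_2<0$, write the right side as
$(X+\lambda_2)(\lambda_2^2+\lambda_2\lambda_3+\lambda_3^2)-\lambda_2^3$.)
Interpolating linearly between the two inequalities gives
\begin{equation} \label{ode}
\dot R-m\dot X\ge\tfrac12X^2\qquad\text{if }\ 0\le m\le1+R/X .
\end{equation}

Let $\alpha$ be the upper limit of $\max(X,0)/R$ as $R\to\infty$ on $\M$, or
zero if $\M$ is compact. It is finite by (\ref{shi}). Suppose that $\alpha>0$.
Rescale along a sequence that realizes the upper limit. By Corollary
\ref{local}, we get a limit flow on a small backward parabolic ball. On it
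$R>0$ and $R+\alpha^{-1}\lambda_1\ge0$, with equality at the center. By the
maximum principle this contradicts (\ref{ode}). Hence $\alpha=0$.

Fix $m_0 > 0$ and consider
\[
\Phi=R+m\lambda_1+a,\qquad a=\frac{e^{m+2}}{1+\t},
\]
as a function on $\M\times[0,m_0]$. It is positive outside of a compact set,
since $\alpha=0$ and $R$ is proper. It is positive at time zero. It is also
positive for $m=0$, since the properness of $R$ and the maximum principle give
$R\ge-\frac3{1+2\t}$. Suppose that $\Phi$ has a zero, and take one at the
earliest time. There $\D_m\Phi\le0$, so $X\ge a$ and
$1+R/X=1+m-a/X\ge m$. The maximum principle and (\ref{ode}) give
\[
0\ge\dot R-m\dot X-\frac{a}{1+\t}\ge\left(\tfrac12-e^{-2}\right)a^2>0 .
\]
So $\Phi>0$ for all $m\ge0$. If $X(1+\t)\ge e^2$ then taking
$m=\log(X(1+\t))-2$ gives the pinching inequality. Otherwise it follows from
$R\ge\max(-3X,-\frac3{1+\t})$.
\end{proof}

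We next show that point selection terminates. If $R(x)\ge1$, let $\N(x,A)$ be
the set of endpoints of paths from $x$, along which $\t$ is nonincreasing, that
have length at most $A$ in the metric $g_{R(x)+|R|}$. By (\ref{shi}), we have
$R\le C(A)R(x)$ on $\N(x,A)$.

\begin{lemma} \label{chain}
For any $A<\infty$, there is no infinite sequence $\{x_k\}$ with $R(x_0)\ge1$,
$x_{k+1}\in\N(x_k,A)$ and $R(x_{k+1})\ge4R(x_k)$.
\end{lemma}

\begin{proof}
Suppose that there is one. Since $\W_{x_i}$ is monotone and bounded, we can
apply Proposition \ref{soliton} to the points $x_i$, at scales with
$\sigma_i\to0$ and $\sigma_iR(x_i)\to\infty$. By Proposition \ref{epsreg} we
are in case (b). Translate and rescale so that $\t(x_i)=0$ and $\sigma_i=1$.

The scalar curvature at time $-1$ converges weakly to $R_N\ge1$. By
(\ref{shi}), if it is very small at a point then it is less than $\frac12$ on
the unit ball around that point. So there is a $c_0>0$ such that for every $L$,
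we have $R\ge c_0$ on $B(p_i,L)$ for large $i$.

As the ratios $R(x_{k+1})/R(x_k)$ lie in $[4,C(A)]$, for large $i$ there is a
$k=k(i)<i$ with $c(A)\le R(x_k)\le c_0/4$ in the present units. Let $w$ be the
heat extension of $\min(d(p_i,\cdot),L)$ from time $-1$. Then $|\nabla w|\le1$,
and Proposition \ref{heat}(3) gives $|\D_\t w|\le C(1+\tR)^{1/2}$ at
nonnegative times. For $k\le j<i$, the path from $x_j$ to $x_{j+1}$ lies at
nonnegative times. It has spatial length at most $AR(x_j)^{-1/2}$ and duration
at most $AR(x_j)^{-1}$. Summing a geometric series gives
$|w(x_k)-w(x_i)|\le C(A)$.

Also $\limsup_iw(x_i)\le(4\pi)^{-3/2}\int_Nd(p,\cdot)e^{-f}<\infty$. Hence
$w(x_k)\le C'$ for large $i$, with $C'$ independent of $L$. Take $L=2C'$. Then
$\nu_{x_k,-1}(B(p_i,L))\ge\frac12$, so (\ref{Theta}) gives
$\tR(x_k)\ge c_0/2$. Since $\tR-R\to0$, this contradicts the choice of $k$.
\end{proof}

\begin{proposition} \label{canonical}
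For every $\eps'>0$, each point of $\M$ with sufficiently large scalar
curvature is $\eps'$-close, after rescaling, to a point in a $\kappa$-solution.
\end{proposition}

\begin{proof}
We follow Perelman's proof \cite[Theorem 12.1]{Per02}, in the form of
\cite[Theorem 52.7]{KL08}. We can assume that $\eps'$ is small. Suppose that
the conclusion fails at points $x_i$ with $R(x_i)\to\infty$. By Lemma
\ref{chain}, we can assume that it holds at every point of $\N(x_i,i)$ where
$R\ge4R(x_i)$. Translate and rescale so that $\t(x_i)=0$ and $R(x_i)=1$.

We use the following fact, which is established in the second and third steps
of the cited proof. Suppose that a sequence of pointed time slices of
three-dimensional Ricci flows has bounded curvature at the basepoints, the
local control of Corollary \ref{local}, uniform noncollapsing, and pinching
that makes the limits nonnegatively curved. Suppose also that the points with
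$R>4$ in the limit are approximated by points that are $\eps'$-close to
$\kappa$-solutions. Then a subsequence converges smoothly to a complete
manifold with bounded nonnegative curvature. (An end at finite distance would
be covered by necks, and would have a nonflat tangent cone, contradicting
Hamilton's strong maximum principle. A complete limit with unbounded curvature
would contain arbitrarily small necks, which is impossible in nonnegative
curvature.)

This fact applies to the slices through any points $y_i\in\N(x_i,A)$, with $A$
fixed. Indeed, each point of the possibly incomplete limit is joined to the
basepoint by a compact path. So it is approximated by points of $\N(x_i,A')$,
for some fixed $A'$.

Fix $\bar\tau<\infty$. Since $g^{qp}$ is complete, \cite[Section 5]{KL18} shows
that the reduced distance from $x_i$ is at most $\frac32$ somewhere on each
earlier slice. So there are curves $\gamma_i(\tau)\in\M_{-\tau}$, starting at
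$x_i$, with
\[
\int_0^{\bar\tau}\sqrt\tau\,(R+|\dot\gamma_i|^2)\,d\tau\le4\sqrt{\bar\tau}.
\]
Here $R\ge-o(1)$. By the Cauchy--Schwarz inequality, $\gamma_i$ stays in the
controlled parabolic ball around $x_i$ for a definite time. After that time the
displayed integral bounds its $g_{1+|R|}$-length. So $\gamma_i$ lies in
$\N(x_i,A)$, with $A=A(\bar\tau)$.

For each $\tau\in[0,\bar\tau]$, the slices pointed at $\gamma_i(\tau)$ thus
subconverge to a complete manifold with bounded curvature. By Corollary
\ref{local}, the convergence extends to a time interval on both sides of
$-\tau$ in $[-\bar\tau,0]$. Hence a limit flow can be continued backward from
time zero over all of $[-\bar\tau,0]$. Letting $\bar\tau\to\infty$, a
subsequence of the flows pointed at $x_i$ converges to a complete ancient flow.
It is nonflat, nonnegatively curved and noncollapsed at all scales, and it has
bounded curvature on compact time intervals. So it is a $\kappa$-solution,
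contrary to the choice of $x_i$.
\end{proof}

This completes the proofs of Theorems \ref{main} and \ref{t1}.

\section{Singular sets and smooth continuations} \label{sec8}

In this section we verify admissibility in the two remaining cases.

\begin{proof}[Proof of Theorem \ref{t2}]
Fix $T$. By distance distortion, there is a universal $c\in(0,1)$ such that $s$
lies between $c\,s(m)$ and $c^{-1}s(m)$ on $P_\pm(m,c^2s(m))$. Using a
partition of unity, choose a continuous function $F$ on $\M_{\le T}$ that is
uniformly comparable to $s^{-2}/\log(e/s)$. The volume hypothesis gives
$\int F^2\le C\sum_{k\ge1}k^{-2}<\infty$.

Consider a path of finite $g_F$-length. To go from a point with $s\ge c^{k}$ to
a point with $s<c^{k+3}$, it must leave a parabolic ball of radius comparable
to $c^k$, on which $F$ is comparable to $c^{-2k}/k$. This requires a length of
at least $c'/k$. Since $\sum1/k=\infty$, the function $s$ is bounded away from
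zero along the path, and so the path converges. Hence $g_F$ is complete, $\M$
is admissible up to time $T$, and Theorem \ref{main} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
We can assume that $g(0)$ is normalized. Gluing the two flows along $\Omega$
gives a Ricci flow spacetime $\M$ whose time-$T$ slice is $\Omega$. By Theorem
\ref{main} and the uniqueness theorem of \cite{BK22}, it is enough to show that
$g^{qp}$ is complete. Translate time so that the singular time is zero.

Put $P=R+4$ at nonpositive times. By \cite{Per02,Per03}, $P$ is proper there,
the flow is noncollapsed, and (\ref{shi}) holds. Let $P_0$ be the restriction
of $P$ to $\Omega$, extended by $\infty$ to $N-\Omega$. For $y\in\Omega$, the
time-zero ball of radius $cP_0(y)^{-1/2}$ around $y$ is relatively compact and
almost Euclidean. Apply pseudolocality \cite[Theorem 10.3]{Per02} to $g'$ on
the closed manifold $N$, starting from times that tend to zero. Then apply
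Shi's estimates with initial derivative bounds. We find a $c_1>0$ such that at
points $(y,t)$ with $0\le t\le c_1/P_0(y)$,
\begin{equation} \label{pseudo}
R+4\ge\tfrac12P_0,\qquad|\nabla\log P_0|^2+|\Delta\log P_0|\le CP_0 .
\end{equation}

Let $c_2\le c_1$ be small. Given $t>0$, put $A=c_2/t$, and suppose that
$P_0(y)\ge A$. Let $\chi$ be a cutoff function of $P_0/A$ that is one where
$P_0\le A/2$ and zero where $P_0\ge A$. It is smooth on $N$. By (\ref{pseudo}),
$|\Delta\chi|\le CA$ at times in $(0,t]$. Let $\nu_{t'}$ be the conjugate heat
kernel measures of $g'$, based at $(y,t)$. Since $\chi(y)=0$, we have
$\int\chi\,d\nu_{t'}\le Cc_2\le\frac12$ for all $t'\in(0,t)$.

Suppose that $R\ge-R_0$, with $R_0\ge4$. Then the densities of $\nu_{t'}$ stay
bounded as $t'\to0$. Also, the volume form of $g'(t')$ on $\Omega$ is at most
$e^{R_0t'}$ times the volume form at time zero, which has finite mass. As
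$\Omega$ has full measure in $N$, the measures $\nu_{t'}$ are tight in $\Omega$
as $t'\to0$. It follows that
\[
R(y,t)+R_0\ge\liminf_{t'\to0}\int(1-\chi)(R+R_0)\,d\nu_{t'}\ge\frac A4 .
\]
With (\ref{pseudo}), this shows that $R+R_0\ge\frac14\min(P_0,c_2/t)$ at all
positive times.

Put $\rho=\log P$ for $t\le0$ and $\rho=\log\min(P_0,c_2/t)$ for $t>0$. This
function is locally Lipschitz and proper. By what we have shown,
$|\nabla\rho|^2+|\D_\t\rho|\le C(1+|R|)$. So $\rho$ is Lipschitz with respect
to $g^{qp}$, and $g^{qp}$ is complete.
\end{proof}

\end{document}
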